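\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}

\title[Discrete oscillatory singular integrals]{Weak type (1,1) estimates for discrete oscillatory singular integral operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that singular integrals on $\Z^d$ with a polynomial phase, and their maximal truncations, are of weak type (1,1), uniformly in the coefficients of the phase. As a consequence, the polynomially modulated ergodic Hilbert transform of an integrable function converges almost everywhere. A counterexample shows that the cancellation of the kernel is needed at the endpoint even when it is not needed on $\ell^p$.
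\end{abstract}
\maketitle

\section{Introduction}
Fix integers $d,D\ge1$ and write $e(t)=e^{2\pi it}$. Let $K$ be a Calder\'on--Zygmund kernel on $\Z^d$, normalized so that $K(0)=0$ and
\begin{equation}\label{CZ}
|K(x)|\le|x|^{-d},\quad |K(x)-K(x')|\le|x|^{-d-1},\quad \Big|\sum_{|v|\le N}K(v)\Big|\le1
\end{equation}
whenever $x\ne0$, $|x-x'|=1$ and $N\ge1$. For a real polynomial $P(x,y)$ of degree at most $D$ we consider the operators
\begin{align*}
T_Pf(x)&=\sum_{y\in\Z^d}e(P(x,y))K(x-y)f(y),\\
T_P^\sharp f(x)&=\sup_{N\ge1}\Big|\sum_{|x-y|\le N}e(P(x,y))K(x-y)f(y)\Big|.
\end{align*}
Stein and Wainger \cite{SW}, extending a theorem of Arkhipov and Oskolkov \cite{AO}, proved that $T_P$ is bounded on $\ell^2$ uniformly in the coefficients of $P$. Pierce \cite{Pi} proved the same on $\ell^p$, $1<p<\infty$. In the continuous setting the endpoint was settled by Chanillo and Christ.

\begin{theorem*}[\cite{CC}]
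For a standard Calder\'on--Zygmund kernel $K$ on $\mathbb R^d$, the operator $f\mapsto\mathrm{p.v.}\int e(P(x,y))K(x-y)f(y)\,dy$ is of weak type $(1,1)$, with a bound which depends on $P$ only through its degree.
\end{theorem*}

Krause and Lacey \cite{KL} extended this to maximal truncations by means of a sparse bound; see also \cite{LS}. To our knowledge the discrete endpoint has remained open, even for the kernel $e(\alpha n^3)/n$ with an arbitrary real $\alpha$. The obstacle is arithmetic. In $\mathbb R^d$ the points $y'$ for which the phases $P(\cdot,y)$ and $P(\cdot,y')$ correlate lie near an algebraic variety, and such a set meets few Calder\'on--Zygmund cubes. In $\Z^d$ they may form a progression or a Bohr set, which can meet every cube and carry the whole of $f$.

We prove the discrete endpoint estimate in full. Write $\av g_I$ for the mean of $g$ over $I$. A family $\cS$ of cubes is \emph{sparse} if there are disjoint sets $E_I\subset I$, $I\in\cS$, with $|E_I|\ge|I|/2$.

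\begin{theorem}\label{main}
There is $C=C(d,D)$ such that
\begin{equation}\label{weak}
\|T_P^\sharp f\|_{\ell^{1,\infty}(\Z^d)}\le C\|f\|_{\ell^1(\Z^d)}.
\end{equation}
Moreover, for $1<r\le2$ and finitely supported $f,g$,
\begin{equation}\label{sparse}
\sum_xT_P^\sharp f(x)|g(x)|\le C(d,D,r)\sup_{\cS\ \mathrm{sparse}}\ \sum_{I\in\cS}|I|\,\av{|f|}_I\,\av{|g|^r}_I^{1/r}.
\end{equation}
\end{theorem}

\begin{corollary}\label{erg}
Let $\tau$ be an invertible measure preserving transformation of a $\sigma$-finite space $X$, and let $P$ be a real polynomial in one variable. For every $f\in L^1(X)$ the limit
\[
\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{e(P(n))}{n}f(\tau^nx)
\]
exists almost everywhere.
\end{corollary}

The case $P=0$ is Cotlar's theorem \cite{Co}. The one-sided analogue fails already for $P(n)=\sqrt2\,n^2$, see Theorem \ref{ex} and Remark (iii) below.

Our argument has two points in common with the paper of Paluszy\'nski and Zienkiewicz \cite{PZ}, which builds on \cite{F1}, \cite{Ch}, \cite{UZ}. The first is to estimate the correlation of two rough dyadic blocks by splitting it into a harmless part and a part which is only bounded, but lives on a thin set. For us the thin set consists of phases close to rational ones. The second, which we take from \cite{PZ}, is that blocks at widely separated scales, though well behaved on $\ell^2$, may combine to destroy a weak type estimate. This leads to our counterexample.

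Since $f$ may concentrate on the thin set, we also sort the blocks by density, following Fefferman's proof of Carleson's theorem \cite{F2} and its polynomial versions by Lie \cite{Li} and Zorin-Kranich \cite{ZK}. The passage to dyadic shifts follows an idea of Petermichl \cite{Pe} and Hyt\"onen \cite{Hy}. Truncations are handled by counting jumps, as in \cite{B}.

Let us compare Theorem \ref{main} with the closest discrete results. For quadratic $P$ the operator $T_P$ is, up to modulations, the adjoint of a linearized Carleson operator, so this case, without truncations, is accessible through Carleson's theorem. Kesler and Mena Arias \cite{KM} proved sparse bounds for $e(\alpha n^2)/n$. Krause, Lacey and Wierdl \cite{KLW} reached $L^1$ for Hardy field phases which stay far from all polynomials. The endpoint theorems of \cite{UZ}, \cite{LV}, \cite{KS} likewise concern sequences with no bias in arithmetic progressions. In the presence of such a bias weak type (1,1) may fail, as it does for averages along the squares \cite{BM}.

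\section{Main Theorem}
A cube is a set $I=u+\{0,\dots,\ell-1\}^d\subset\Z^d$, and $\ell(I)=\ell$ is its side. We put $Mg(x)=\sup_{I\ni x}\av{|g|}_I$. For a $d$-tuple $\omega$ of $2$-adic integers, the grid $\cD^\omega$ consists of the cubes with $\ell=2^j$ and $u\equiv\omega\pmod{2^j}$, $j\ge0$. The symbol $\E$ denotes the Haar average in $\omega$. From now on polynomials are real and of degree at most $D$. Constants depend only on $d$, $D$ and the indicated exponents.

\begin{definition}\label{shift}
Fix a grid, whose cubes we call dyadic, an integer $k\ge1$ and a residue class modulo $k$. Let $\cD'$ consist of the dyadic cubes of side $2^j$ with $j\ge k$ in this class. The \emph{children} of $I\in\cD'$ are its dyadic subcubes of side $2^{-k}\ell(I)$. A \emph{shift of order $k$} is a kernel $S=\sum_{I\in\cD'}a_I$ such that
\begin{enumerate}
\item[(i)] $a_I(x,y)$ is supported in $I\times I$, and $|a_I|\le|I|^{-1}$,
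\item[(ii)] in each variable, $a_I$ is constant on the children of $I$,
\item[(iii)] $\sum_xa_I(x,y)=\sum_ya_I(x,y)=0$.
\end{enumerate}
We put $a_I=0$ for $I\notin\cD'$. Given polynomials $Q_y$, $y\in\Z^d$, and a family $\cG$ of dyadic cubes, we define
\[
S^\sharp_\cG f(x)=\sup_{N\ge0}\Big|\sum_{I\in\cG,\ \ell(I)>N}\ \sum_ye(Q_y(x))\,a_I(x,y)f(y)\Big|.
\]
The subscript is omitted if $\cG$ is the whole grid. We call $\cG$ a \emph{region with top $I_0$} if it consists of subcubes of the dyadic cube $I_0$, and contains every dyadic $I'$ such that $I\subset I'\subset I_0$ for some $I\in\cG$.
\end{definition}

The first of the next two theorems gives Theorem \ref{main}. The second shows the role of the last condition in \eqref{CZ}.

\begin{theorem}\label{model}
Let $S$ be a shift of order $k$, let $Q_y$ be arbitrary polynomials, and let $\cG$ be a region with top $I_0$. If $\av{|f|}_I\le1$ for all $I\in\cG$, then
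\[
\|S^\sharp_\cG f\|_p\le C_p\,k\,\|f\one_{I_0}\|_1^{1/p},\qquad2\le p<\infty.
\]
\end{theorem}

\begin{theorem}\label{ex}
Let $\alpha$ be badly approximable, for instance $\alpha=\sqrt2$. The operator
\[
T_+f(x)=\sum_{n\ge1}\frac{e(\alpha n^2)}{n}f(x-n)
\]
is bounded on $\ell^p(\Z)$ for $1<p<\infty$, but it is not of weak type $(1,1)$.
\end{theorem}

\noindent{\bf Remarks:}

\noindent(i) Theorem \ref{model} assumes no relation between different $Q_y$. Thus Theorem \ref{main} only requires $P$ to be a polynomial in $x$ for each $y$.

\noindent(ii) Theorem \ref{model} is an estimate in a norm. Unlike a weak type estimate, it can be averaged over grids.

\noindent(iii) By Sawyer's theorem \cite{Sa} and Rokhlin's lemma, Theorem \ref{ex} implies that every invertible ergodic non-atomic probability system carries an $f\in L^1$ for which $\sum_{n\ge1}e(\alpha n^2)f(\tau^nx)/n$ diverges on a set of positive measure. So the $L^1$ theorem of \cite{KLW} does not extend to all polynomial phases with badly approximable leading coefficient.

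\medskip
The link between $K$ and the shifts is the following representation.

\begin{lemma}\label{rep}
There are shifts $S_{\omega,k,i}$ of order $k$ on $\cD^\omega$ such that
\[
K(x-y)=C\,\E\sum_{k\ge1}\sum_{i=0}^{k-1}2^{-k}S_{\omega,k,i}(x,y),\qquad x,y\in\Z^d.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $j\ge1$ put
\[
K_j(x)=K(x)\big(\chi(2^{-j}|x|)-\chi(2^{1-j}|x|)\big),\qquad c_j=\sum_xK_j(x).
\]
Then $K=\sum K_j$, and $|c_1+\dots+c_j|\le1$ by \eqref{CZ}. Let
\[
\Theta_j(v)=2^{-jd}\prod_{i=1}^d(1-2^{-j}|v_i|)_+ .
\]
This is the law of the difference of two independent uniform points of a cube of side $2^j$. Put $\Phi_{i,j}=\Theta_i*\dots*\Theta_{j-1}$, with $\Phi_{j,j}$ the unit mass at $0$, and $G_j=\sum_{i=1}^jK_i*\Phi_{i,j}$. Then $G_0=0$, $G_j$ is supported in $[-2^j,2^j]^d$, and
\begin{equation}\label{rec}
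G_{j+1}=G_j*\Theta_j+K_{j+1}.
\end{equation}
With $\nabla$ the discrete gradient, we claim that
\begin{equation}\label{G}
\|\nabla^lG_j\|_\infty\le C2^{-j(d+l)},\qquad l=0,1.
\end{equation}
We have $\|\nabla^l\Phi_{i,j}\|_\infty\le C2^{-j(d+l)}$ for $l\le1$ if $i<j$. This also holds for $l=2$ if $i\le j-2$, because $\|\nabla\Theta_{j-2}\|_1\le C2^{-j}$. The function $\Psi_i=K_i-c_i\Phi_{0,i}$ has sum zero, is supported in $[-2^i,2^i]^d$, and obeys the bounds \eqref{G} with $i$ in place of $j$. Hence
\[
\|\nabla^l(\Psi_i*\Phi_{i,j})\|_\infty\le C2^{i-j}2^{-j(d+l)},\qquad l=0,1,
\]
where we use the cancellation of $\Psi_i$ for $i\le j-2$ and its smoothness otherwise. Since $G_j=(c_1+\dots+c_j)\Phi_{0,j}+\sum_{i=1}^j\Psi_i*\Phi_{i,j}$, we get \eqref{G}.

For a cube $I$ with corner $u$ and side $2^{j+2}$, let $I^\circ=u+[2^j,2^{j+1})^d$ and
\[
A_I(x,y)=4^d\big(G_j(x-y)-\av{G_j(x-\cdot)}_{I^\circ}\big)\one_{I^\circ}(y).
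\]
This kernel is supported in $I\times I$, is bounded by $C/|I|$, and has sum zero in each variable. A given $y$ lies in $I^\circ$ for some $I\in\cD^\omega$ of side $2^{j+2}$ with probability $4^{-d}$. In that event $I^\circ$ is uniformly distributed among the cubes of side $2^j$ containing $y$. Therefore, by \eqref{rec} and \eqref{G},
\[
\E\sum_{I\in\cD^\omega,\ \ell(I)\ge4}A_I(x,y)=\sum_{j\ge0}(G_j-G_j*\Theta_j)(x-y)=K(x-y).
\]

Let $A_I^k$ be obtained by averaging $A_I$, in both variables, over dyadic cubes of side $\max(2^{-k}\ell(I),1)$. Then $A_I^0=0$ and $A_I=\sum_{k\ge1}(A_I^k-A_I^{k-1})$. The $k$-th term vanishes if $\ell(I)<2^k$, and is bounded by $C2^{-k}/|I|$ in view of \eqref{G}. It remains to sort the cubes by the residue of $\log_2\ell(I)$ modulo $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Q_y=P(\cdot,y)$. By Definition \ref{shift}(i), for $N\ge1$ every shift satisfies
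\[
\Big|S(x,y)\one_{|x-y|\le N}-\sum_{\ell(I)\le N}a_I(x,y)\Big|\le CN^{-d}\one_{|x-y|\le\sqrt dN}.
\]
Hence Lemma \ref{rep} gives
\begin{equation}\label{dom}
T_P^\sharp f\le CMf+C\,\E\sum_{k\ge1}\sum_{i<k}2^{-k}S^\sharp_{\omega,k,i}f.
\end{equation}
The cubes of side greater than $2^J$ contribute at most $C2^{-Jd}\|f\|_1$ to $S^\sharp f$. By Fatou's lemma we may omit them, provided our bounds do not depend on $J$.

Let $\Omega=\{Mf>1\}$, so that $|\Omega|\le C\|f\|_1$. In each dyadic $I_0$ of side $2^J$, apply Theorem \ref{model} with $p=2$ to the region of subcubes not contained in $\Omega$. Summing over $I_0$ we get
\[
\|S^\sharp f\|_{\ell^2(\Z^d\setminus\Omega)}\le Ck\|f\|_1^{1/2}.
\]
The set $\Omega$ does not depend on the grid. So \eqref{dom} and the inequalities of Minkowski and Chebyshev give $|\{T_P^\sharp f>C\}|\le C\|f\|_1$. By homogeneity this is \eqref{weak}.

The bound \eqref{sparse} is classical for $M$, so it suffices to prove it for $S^\sharp$ with constant $C_rk$. Call the dyadic cubes of side $2^J$ principal. If $I_0$ is principal, call principal also its maximal dyadic subcubes $I$ with $\av{|f|}_I>2\av{|f|}_{I_0}$. The principal cubes form a sparse family. The cubes whose smallest principal ancestor is $I_0$ form a region $\cG(I_0)$. Theorem \ref{model} and homogeneity give
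\[
\|S^\sharp_{\cG(I_0)}f\|_{r'}\le C_rk\av{|f|}_{I_0}|I_0|^{1/r'}.
\]
We apply H\"older's inequality on each principal cube and sum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{erg}]
By \eqref{weak} and Calder\'on's transference principle \cite{Ca}, the supremum of the partial sums is of weak type $(1,1)$ on $X$. So it suffices to treat $f\in L^1\cap L^2$. Mirek, Stein and Trojan \cite{MST} proved that for commuting invertible measure preserving maps $\tau_j$, polynomials $p_j\in\Z[n]$ with $p_j(0)=0$, and $F\in L^2$, the sums
\[
\sum_{0<|n|\le N}n^{-1}F\circ\tau_0^{p_0(n)}\cdots\tau_D^{p_D(n)}
\]
converge almost everywhere. Write $P(n)=\sum_{j=0}^D\alpha_jn^j$ and apply this on $X\times\mathbb T$ with $F(x,\theta)=f(x)e(\theta)$. We take $\tau_0=\tau\times\mathrm{id}$ and $p_0(n)=n$. For $j\ge1$ we let $\tau_j$ rotate $\theta$ by $\alpha_j$, and take $p_j(n)=n^j$.
\end{proof}

\section{Lemmas}
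The data of Theorem \ref{model} are now fixed. We write $\mu(A)=\sum_{y\in A}|f(y)|$ and $\mu_0=\mu(I_0)$, and we consider only those $y\in I_0$ for which $f(y)\ne0$. We remove the cubes of side $1$ from $\cG$, since they contribute nothing.

For a cube $I$ with corner $u$ and a polynomial $Q$, let $\|Q\|_I$ be the infimum of the oscillation of $Q-R$ on $u+[0,\ell(I)]^d\subset\mathbb R^d$, taken over polynomials $R$ with integer coefficients. This quantity is even and subadditive in $Q$, and increases with $I$. Also
\begin{equation}\label{osc}
|e(Q(x))-e(Q(y))|\le2\pi\|Q\|_I,\qquad x,y\in I.
\end{equation}
All norms on polynomials modulo constants are equivalent. By scaling, for $J\subset I$ we get
\begin{equation}\label{grow}
\|Q\|_J\le C_0\frac{\ell(J)}{\ell(I)}\|Q\|_I,\qquad
\|Q\|_I\le C_0\Big(\frac{\ell(I)}{\ell(J)}\Big)^D\|Q\|_J.
\end{equation}
Put $b_n=n+Dk+C_1$, where $C_1$ is an integer with $2^{C_1}\ge20C_0^2$. If $I',J\subset I$, $\ell(I')\ge2^{-k}\ell(I)$ and $\ell(J)\le2^{-b_n}\ell(I)$, then \eqref{grow} gives
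\begin{equation}\label{buffer}
\|Q\|_J\le\tfrac1{20}2^{-n}\|Q\|_{I'}.
\end{equation}

All the arithmetic is contained in the next lemma, which provides the splitting of correlations. It is important that $\mathcal R_n$ does not depend on the cube.

\begin{lemma}\label{weyl}
There is $\gamma\in(0,\frac14]$, and for each $n\ge0$ a set $\mathcal R_n$ of at most $2^{n/4}$ polynomials, such that for every cube $I$ and every polynomial $Q$
\[
|\av{e(Q)}_I|\le C2^{-\gamma n}+\sum_{R\in\mathcal R_n}\one_{\{\|Q-R\|_I\le2^n\}}.
\]
\end{lemma}

\begin{proof}
Let $u$ be the corner of $I$ and write $Q(u+x)=\sum_\kappa\alpha_\kappa x^\kappa$. We use the inverse form of Weyl's inequality, which is the case of the circle and of equal sides in \cite[Theorem 8.6]{GT}. It gives $A=A(d,D)\ge1$ with the following property. If $0<\eta\le\frac12$ and $|\av{e(Q)}_I|\ge\eta$, then for some integer $1\le q\le\eta^{-A}$
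\[
\operatorname{dist}(q\alpha_\kappa,\Z)\le\eta^{-A}\ell(I)^{-|\kappa|}\quad\text{for all }\kappa\ne0.
\]
(If $\ell(I)$ is bounded by a fixed power of $1/\eta$, this holds with $q=1$ after enlarging $A$.)

Let $s$ be the number of monomials of degree at most $D$. Integer translations preserve the polynomials with coefficients in $q^{-1}\Z$. Hence $\|Q-R\|_I\le s\eta^{-A}$ for some $R$ with coefficients in $q^{-1}\Z\cap[0,1)$. As $q$ varies there are at most $\eta^{-A(s+1)}$ such $R$. For large $n$ take $\eta=2^{-\gamma n}$ with $\gamma=1/(4A(s+1))$. For bounded $n$ take $\mathcal R_n$ empty.
\end{proof}

We next record where $\mu$ concentrates on nearly equal phases. For $I\in\cG$ and a polynomial $\xi$ let
\[
E(I,\xi)=\{y\in I:\|Q_y-\xi\|_I\le1\}.
\]
For $m\ge1$ call the pair $(I,\xi)$ \emph{$m$-heavy} if $\mu(E(I,\xi))>2^{-m}|I|$. Going through the cubes from the largest to the smallest, select $m$-heavy pairs for as long as their sets $E$ can be kept disjoint. Denote the selected family by $\cT_m$ and its members by $t=(I_t,\xi_t)$. Then $\sum_{t\in\cT_m}|I_t|\le2^m\mu_0$. The set $E$ of any $m$-heavy pair meets that of a selected pair whose cube is at least as large. Thus
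\begin{equation}\label{cover}
(I,\xi)\text{ $m$-heavy}\ \Longrightarrow\ I\subset I_t,\ \|\xi-\xi_t\|_I\le2\ \text{ for some }t\in\cT_m.
\end{equation}
Let $\cT$ be the disjoint union of the $\cT_m$, and give $t\in\cT_m$ the weight $w(t)=2^{-m}/(4m^2)$. We regard $w$ as a measure on $\cT$. Then
\begin{equation}\label{pack}
\sum_{t\in\cT}w(t)|I_t|\le\mu_0/2.
\end{equation}

The cubes $I\in\cG$ with $w\{t:I_t\supset I\}\le1$ form a region $\cG_1$. By \eqref{pack}, the maximal cubes of $\cG\setminus\cG_1$ have total cardinality at most $\mu_0/2$. Since they belong to $\cG$, their total $\mu$-measure is also at most $\mu_0/2$. We can repeat the whole construction in each of them, and so on. The tops of the $s$-th generation are disjoint and have total $\mu$-measure at most $2^{-s}\mu_0$. Hence Theorem \ref{model} reduces to
\begin{equation}\label{goal}
\|S^\sharp_{\cG_1}f\|_p\le C_pk\mu_0^{1/p}.
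\end{equation}

The cubes of $\cG_1$ containing $y$ form the \emph{chain} of $y$. For $I$ in this chain let
\[
\cT(I,y)=\{t\in\cT:I_t\supset I,\ \|Q_y-\xi_t\|_I\le3\}.
\]
The weight of this set is at most $1$. It is positive by \eqref{cover}, since $(I,Q_y)$ is $m$-heavy for large $m$. We say that $I$ has \emph{level} $n\ge0$ for $y$ if
\[
2^{-n-1}<w(\cT(I,y))\le2^{-n}.
\]
The set $\cT(I,y)$ shrinks as $I$ grows, so the level is nondecreasing up the chain. Put $\delta_n=2^{d+3}(n+1)^22^{-n}$.

\begin{lemma}\label{dens}
Let $\xi$ be a polynomial. Suppose that the chain of each $y\in Y$ contains a cube $J(y)$ of level at least $n$ with $\|Q_y-\xi\|_{J(y)}\le1$. Then $Y$ is covered by disjoint dyadic cubes $L$, each meeting $Y$, such that
\[
\mu(Y\cap L)\le\delta_n|L|,\qquad L\subset J(y)\ \text{ for all }y\in Y\cap L.
\]
\end{lemma}

\begin{proof}
Let $\mathcal U\subset\cG_1$ consist of the dyadic subcubes of $I_0$ which contain some $J(y)$. Take $U\in\mathcal U$, say $U\supset J(y)$, and let $\rho=\mu(E(U,\xi))/|U|\le1$. If $\rho>0$, choose $m\ge1$ with $2^{-m}<\rho\le2^{1-m}$. The pair $t\in\cT_m$ which \eqref{cover} assigns to $(U,\xi)$ belongs to $\cT(J(y),y)$. Hence $2^{-m}/(4m^2)\le2^{-n}$. Considering separately $m\le n+1$ and $m>n+1$, we obtain $\rho\le2^{-d}\delta_n$.

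The maximal dyadic subcubes $L$ of $I_0$ which are not in $\mathcal U$ partition $I_0$. We keep those which meet $Y$. The dyadic cube $\hat L\supset L$ of side $2\ell(L)$ belongs to $\mathcal U$. If $y\in Y\cap L$, then $L$ does not contain $J(y)$, so $\hat L\subset J(y)$. It follows that $Y\cap L\subset E(\hat L,\xi)$, and the lemma is proved.
\end{proof}

The next lemma removes the supremum over truncations.

\begin{lemma}\label{jump}
For $I\in\cD'$, $I\subset I_0$, let $\phi_I$ and $v_I$ be functions supported in $I$, where $v_I$ takes values in a Hilbert space and is constant on the children of $I$. Suppose that for some function $\rho\ge0$ we have $|\sum_{\cS}\phi_I|\le\rho\,|\sum_{\cS}v_I|$ for every family $\cS$ of these cubes. Then for each $\eta>0$ the cubes can be partitioned into families $\cS_1,\cS_2,\dots$ so that
\[
\sup_N\Big|\sum_{\ell(I)>N}\phi_I\Big|\le\eta\rho+\nu^{1/2}\Big(\sum_i\Big|\sum_{I\in\cS_i}\phi_I\Big|^2\Big)^{1/2},
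\]
where $\nu(x)$ is the number of $i$ with $|\sum_{I\in\cS_i}v_I(x)|>\eta$.
\end{lemma}

\begin{proof}
List the cubes containing $x$ from the largest down, and cut the list into consecutive runs. A run is closed as soon as the sum of $v_I(x)$ over it exceeds $\eta$ in norm. The number $i$ of the run containing $I$ depends only on the $v_{I'}(x)$ with $I'\supsetneq I$. So it is the same for all $x\in I$, and we put $I$ in $\cS_i$. An initial segment of the list consists of at most $\nu(x)$ closed runs and a remainder, which contributes at most $\eta\rho(x)$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

We will combine this lemma with an elementary inequality. If $0\le F\le F_1+F_2$ with $F_1,F_2\ge0$, then for $p\ge2$ and $0<\epsilon\le1$
\begin{equation}\label{interp}
\|F\|_p^p\le4\epsilon^{-1}\big(\|F_1\|_1+\|F_2\|_2^2\big)+\epsilon\|F\|_{2p}^{2p}.
\end{equation}
Indeed, $F^p\le\epsilon F^{2p}$ where $F^p\ge1/\epsilon$. Elsewhere $F^p\le\epsilon^{-1}\min(F,F^2)$, and $\min(F,F^2)\le2F_1+4F_2^2$.

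We first estimate sums in which every point is given a single cube.

\begin{lemma}\label{single}
For each $y\in Y$ let $I(y)$ be a cube in the chain of $y$. Put $\phi_y=f(y)e(Q_y)a_{I(y)}(\cdot,y)$ and
\[
F=\sup_N\Big|\sum_{\ell(I(y))>N}\phi_y\Big|,\qquad\sigma=\sum_{y\in Y}\frac{|f(y)|}{|I(y)|}\one_{I(y)}.
\]
\begin{enumerate}
\item[(i)] We have $F\le\sigma$, and $\|\sigma\|_p^p\le C_p\mu_0$ for $1\le p<\infty$.
\item[(ii)] Suppose that the chain of each $y\in Y$ contains a cube $J(y)$ of level at least $n$ with $\ell(J(y))\le2^{-b_n}\ell(I(y))$. Then $\|F\|_p^p\le C_p2^{-\gamma n/10}\mu_0$ for $2\le p<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Clearly $F\le\sigma$. For an integer $p$,
\[
\|\sigma\|_p^p\le p!\sum_{I(y_1)\supset\dots\supset I(y_p)}\frac{|f(y_1)|\cdots|f(y_p)|}{|I(y_1)|\cdots|I(y_{p-1})|}\le p!\,\mu_0.
\]
Here we sum in $y_p,\dots,y_1$ in turn and use $\mu(I)\le|I|$. Other exponents follow by H\"older's inequality.

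(ii) We may assume that all $I(y)$ belong to $\cD'$. Let $I(y)\subset I(y')$. Both amplitudes in the product $\phi_y\overline{\phi_{y'}}$ are constant on the children of $I(y)$. We apply Lemma \ref{weyl} on each child, and then \eqref{buffer}. This gives
\[
\Big|\sum_x\phi_y\overline{\phi_{y'}}\Big|\le\frac{|f(y)f(y')|}{|I(y')|}\Big(C2^{-\gamma n}+\sum_{R\in\mathcal R_n}\one_{\{\|Q_y-Q_{y'}-R\|_{J(y)}\le1\}}\Big).
\]
Fix $y'$ and $R$. By Lemma \ref{dens} with $\xi=Q_{y'}+R$, the points $y$ with $I(y)\subset I(y')$ for which the indicator equals $1$ have $\mu$-measure at most $\delta_n|I(y')|$. Since $2^{n/4}\delta_n\le C2^{-\gamma n}$, we conclude that
\begin{equation}\label{orthA}
\Big\|\sum_{y\in Y'}\phi_y\Big\|_2^2\le C2^{-\gamma n}\mu(Y')\quad\text{for every }Y'\subset Y.
\end{equation}

Apply Lemma \ref{jump} with $\rho=1$, $\eta=2^{-\gamma n/3}$ and
\[
\phi_I=\sum_{I(y)=I}\phi_y,\qquad v_I=\sum_{I(y)=I}|f(y)|\,|I|^{-1}\one_I .
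\]
Then $\nu\le\sigma/\eta$. Since also $F\le\sigma$, we have $F\le F_1+F_2$, where $F_1$ is the last term in Lemma \ref{jump} and $F_2=\min(\eta,\sigma)$. We have $\|F_2\|_2^2\le\eta\mu_0$. By Cauchy--Schwarz and \eqref{orthA},
\[
\|F_1\|_1\le(\mu_0/\eta)^{1/2}(C2^{-\gamma n}\mu_0)^{1/2}\le C\eta\mu_0.
\]
The claim follows from (i) and \eqref{interp} with $\epsilon=\eta^{1/2}$.
\end{proof}

A point may have arbitrarily many cubes of one level. Call a cube of level $n$ \emph{stable} for $y$ if the chain of $y$ has at least $b_n$ cubes of level $n$ strictly above it, and at least $b_n$ strictly below it.

\begin{lemma}\label{stable}
Let $\mathcal C_n(y)$ be the set of stable cubes of level $n$ for $y$. For $2\le p<\infty$,
\[
\Big\|\sup_N\Big|\sum_y\ \sum_{I\in\mathcal C_n(y),\ \ell(I)>N}f(y)e(Q_y)a_I(\cdot,y)\Big|\Big\|_p^p\le C_p2^{-\gamma n/10}\mu_0.
\]
\end{lemma}

This is the only step that needs the cancellation of the $a_I$. It is carried out in Section 4.

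\begin{proof}[Proof of Theorem \ref{model}]
We prove \eqref{goal}. By Lemma \ref{stable}, summed over $n$, the stable cubes contribute at most $C_p\mu_0^{1/p}$.

List the other cubes in the chain of $y$ in increasing order as $I_1(y),I_2(y),\dots$. At most $2b_n$ of them have level $n$. Put $s_n=(2n+1)b_n$. If $s>s_n$, then at least $b_n$ of the cubes $I_1(y),\dots,I_{s-1}(y)$ have level at least $n$. So Lemma \ref{single}(ii) applies to the cubes $I_s(y)$, with $Y$ the set of $y$ for which $I_s(y)$ exists. We use this for $s_n<s\le s_{n+1}$, and Lemma \ref{single}(i) for $s\le s_0$. The total contribution is at most
\[
C_p\Big(s_0+\sum_{n\ge0}s_{n+1}2^{-\gamma n/(10p)}\Big)\mu_0^{1/p}\le C_pk\mu_0^{1/p}.\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{stable}}
Fix $n$, and let $Y$ be the set of $y$ with $\mathcal C_n(y)\ne\emptyset$. For $y\in Y$ let $H(y)$ be the largest and $B(y)$ the smallest cube of level $n$ in the chain of $y$. Put $\cT^y=\cT(H(y),y)$, so that $w(\cT^y)>2^{-n-1}$.

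We begin by grouping points with nearly equal phases. Go through $Y$ in order of decreasing $\ell(H(y))$, and select $y$ if $H(y)\times\cT^y$ is disjoint from the corresponding sets of the points already selected. Let $Z$ be the set of selected points. Assign each $y\in Y$ to one $z\in Z$ with $H(y)\subset H(z)$ and $\cT^y\cap\cT^z\ne\emptyset$. This partitions $Y$ into sets $Y_z$. By the triangle inequality and \eqref{buffer},
\begin{equation}\label{close}
\|Q_y-Q_z\|_{H(y)}\le6,\qquad\|Q_y-Q_z\|_{B(y)}\le\tfrac{3}{10}\qquad(y\in Y_z).
\end{equation}

Let $\mathcal N=\sum_{z\in Z}\one_{H(z)}$. For fixed $x$, the sets $\cT^z$ with $x\in H(z)$ are disjoint. They all lie in $\{t:I_t\supset H\}$, where $H\in\cG_1$ is the smallest of these cubes $H(z)$. The definition of $\cG_1$ and \eqref{pack} therefore give
\begin{equation}\label{count}
\|\mathcal N\|_\infty\le2^{n+1},\qquad\|\mathcal N\|_1\le2^n\mu_0.
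\end{equation}

For $y\in Y_z$ put $c_y=e(Q_y(y)-Q_z(y))$. A cube $I\in\mathcal C_n(y)$ has side $2^{-i}\ell(H(y))$ with $i\ge b_n$. By \eqref{osc}, \eqref{grow} and \eqref{close}, we have $|e(Q_y)-c_ye(Q_z)|\le C2^{-i}$ on $I$. Apply the bound for $\sigma$ from Lemma \ref{single}(i) for each $i$. We see that replacing $e(Q_y)$ by $c_ye(Q_z)$ produces an error of $\ell^p$ norm at most $C_p2^{-n}\mu_0^{1/p}$. It thus suffices to estimate
\[
F=\sup_N\Big|\sum_{z\in Z}e(Q_z)\sum_{\ell(I)>N}h_{z,I}\Big|,\qquad
h_{z,I}=\sum_{y\in Y_z:\ I\in\mathcal C_n(y)}c_yf(y)a_I(\cdot,y).
\]
The function $h_{z,I}$ is supported in $I$, has sum zero, and is constant on the children of $I$. It vanishes unless $I\in\cD'$ and $I\subset H(z)$.

\medskip\noindent\emph{The size of one group.} Put $h_z=\sum_Ih_{z,I}$. We claim that
\begin{equation}\label{tree}
\|h_z\|_q^q\le C_q\,\delta_n^{q-1}\mu(Y_z),\qquad1<q<\infty.
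\end{equation}
Let $g\in\ell^{q'}$. For $I\in\cD'$, $I\subset I_0$, let $u_I(y)=\sum_xa_I(x,y)g(x)$,and let $u=\sum_Iu_I$. Let $\Delta_Ig$ equal $\av g_{I'}-\av g_I$ on each child $I'$ of $I$, and vanish outside $I$. By Definition \ref{shift}, the $u_I$ are martingale differences for the filtration generated by $\cD'$ and the children, and
\[
|u_I|\le\av{|\Delta_Ig|}_I\one_I.
\]
Recall that for every filtration the norms in $L^{q'}$ of a martingale and of its square function are comparable. Recall also that
\[
\Big\|\Big(\sum_j|\mathsf E_jg_j|^2\Big)^{1/2}\Big\|_{q'}\le C_q\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_{q'}
\]
for its conditional expectations $\mathsf E_j$. In both facts the constants depend only on $q$, see \cite[Chapter IV]{St}. Hence $\|u\|_{q'}\le C_q\|g\|_{q'}$.

The cubes of $\mathcal C_n(y)$ are consecutive. So, if any of them belongs to $\cD'$,
\[
\sum_{I\in\mathcal C_n(y)\cap\cD'}u_I(y)=\av u_{I'}-\av u_{I''},
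\]
where $I''$ is the largest cube in the sum and $I'\ni y$ is a child of the smallest. Both contain $B(y)$, because $b_n\ge k$. The sum is therefore at most $2\min_{B(y)}Mu$ in absolute value. By \eqref{close} we may apply Lemma \ref{dens} to $Y_z$ with $\xi=Q_z$ and $J(y)=B(y)$. We get
\[
\Big|\sum_xh_zg\Big|\le2\sum_L\mu(Y_z\cap L)\min_LMu\le2\mu(Y_z)^{1/q}\delta_n^{1/q'}\|Mu\|_{q'},
\]
and \eqref{tree} follows by duality.

A truncated sum $\sum_{\ell(I)>N}h_{z,I}(x)$ is the mean of $h_z$ over a cube containing $x$. Hence $F\le\sum_z\one_{H(z)}Mh_z$. By H\"older's inequality, \eqref{count} and \eqref{tree},
\begin{equation}\label{crude}
\|F\|_q^q\le C_q(2^n\delta_n)^{q-1}\mu_0\le C_q(n+1)^{2q}\mu_0.
\end{equation}
Only a power of $n$ is lost here, so any exponential saving will suffice.

\medskip\noindent\emph{Correlations between groups.} For an arbitrary family $\cS$ of cubes put $g_z=\sum_{I\in\cS}h_{z,I}$. We show that
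\begin{equation}\label{orthB}
\Big\|\sum_ze(Q_z)g_z\Big\|_2^2\le C2^{(1-\gamma)n}\sum_z\|g_z\|_2^2.
\end{equation}
Let $\mathcal I_z$ consist of the cubes $I\in\cD'$, $I\subset H(z)$, which contain some $I'$ with $h_{z,I'}\ne0$. A \emph{leaf} of $z$ is a child of a member of $\mathcal I_z$ which is not itself in $\mathcal I_z$. The leaves of $z$ are disjoint and cover the support of $g_z$, and $g_z$ is constant on each of them. Let $L_z(x)$ be the leaf of $z$ containing $x$, if there is one. The main point is the following.

\smallskip
$(*)$ \emph{For every $x$ and every polynomial $\xi$ there is at most one $z\in Z$ such that $L_z(x)$ exists and $\|Q_z-\xi\|_{L_z(x)}\le2^n$.}
\smallskip

Suppose that $z\ne z'$ both have this property, with $L_z(x)\subset L_{z'}(x)$. Let $I\in\mathcal I_z$ be the cube of which $L_z(x)$ is a child. Then $I\subset H(z)\cap H(z')$, so $\cT^z$ and $\cT^{z'}$ are disjoint. The cube $I$ contains a member of $\mathcal C_n(y)$ for some $y\in Y_z$. Thus $B(y)\subset I$ and $\ell(B(y))\le2^{-b_n}\ell(I)$. By \eqref{buffer},
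\[
\|Q_z-Q_{z'}\|_{B(y)}\le\tfrac1{10},\qquad
\|Q_z-\xi_t\|_{B(y)}\le\tfrac3{20},\qquad
\|Q_{z'}-\xi_{t'}\|_{B(y)}\le\tfrac3{20}
\]
for all $t\in\cT^z$ and $t'\in\cT^{z'}$. Together with \eqref{close} this shows that $\cT^z\cup\cT^{z'}\subset\cT(B(y),y)$. The last set then has weight greater than $2^{-n}$, although $B(y)$ has level $n$. This proves $(*)$.

Now expand the square in \eqref{orthB}. Two intersecting leaves are nested. So the left side is at most twice the sum of the quantities
\[
\Big|\sum_{x\in L}e(Q_z-Q_{z'})g_z\overline{g_{z'}}\Big|=\big|\av{e(Q_z-Q_{z'})}_L\big|\sum_{x\in L}|g_zg_{z'}|
\]
over all $z,z'$ and all leaves $L$ of $z$ contained in a leaf of $z'$. We apply Lemma \ref{weyl} on $L$. For fixed $x$, $z'$ and $R\in\mathcal R_n$, statement $(*)$ with $\xi=Q_{z'}+R$ shows that the indicator is nonzero for at most one $z$. We arrive at the bound
\[
C\sum_x\Big(2^{-\gamma n}\Big(\sum_z|g_z|\Big)^2+2^{n/4}\max_z|g_z|\sum_z|g_z|\Big).
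\]
By \eqref{count}, at most $2^{n+1}$ of the $g_z(x)$ are nonzero. So this is at most $C(2^{(1-\gamma)n}+2^{3n/4})\sum_z\|g_z\|_2^2$, which proves \eqref{orthB}.

\medskip\noindent\emph{The truncations.} Apply Lemma \ref{jump} with
\begin{gather*}
\phi_I=\sum_ze(Q_z)h_{z,I},\qquad v_I=(h_{z,I})_{z\in Z}\in\ell^2(Z),\\
\rho=\mathcal N^{1/2},\qquad\eta^2=2^{-n-\gamma n/2}.
\end{gather*}
We get $F\le F_1+F_2$, where $F_2=\eta\rho$ and $F_1$ is the last term in that lemma. By \eqref{count}, $\|F_2\|_2^2\le2^{-\gamma n/2}\mu_0$.

The $v_I$ are mutually orthogonal. By \eqref{tree} with $q=2$,
\[
\sum_i\Big\|\sum_{I\in\cS_i}v_I\Big\|_2^2=\sum_z\|h_z\|_2^2\le C\delta_n\mu_0.
\]
In particular $\|\nu\|_1\le C\eta^{-2}\delta_n\mu_0$. Cauchy--Schwarz and \eqref{orthB}, applied to each $\cS_i$, now give
\[
\|F_1\|_1\le C\eta^{-1}2^{(1-\gamma)n/2}\delta_n\mu_0\le C(n+1)^22^{-\gamma n/4}\mu_0.
\]
Finally, \eqref{interp} with $\epsilon=2^{-\gamma n/8}$ and \eqref{crude} with $q=2p$ yield
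\[
\|F\|_p^p\le C_p(n+1)^{4p}2^{-\gamma n/8}\mu_0\le C_p2^{-\gamma n/10}\mu_0.
\]
This completes the proof of Lemma \ref{stable}, and with it that of Theorem \ref{main}.\qed

\section{A counterexample}
We turn to Theorem \ref{ex}. Constants may now depend on $\alpha$. For badly approximable $\alpha$, Hardy and Littlewood \cite{HL} proved that
\[
\sup_{\xi\in\mathbb R}\Big|\sum_{n=1}^Ne(\alpha n^2+\xi n)\Big|\le C\sqrt N.
\]
Let $T_{>N}$ be the part of $T_+$ with $n>N$. Summation by parts gives
\begin{equation}\label{tail}
\|T_{>N}\|_{\ell^2\to\ell^2}\le CN^{-1/2}.
\end{equation}
The dyadic blocks of $T_+$ are uniformly bounded on $\ell^1$ and $\ell^\infty$. By interpolation with \eqref{tail} their norms on $\ell^p$ are summable for $1<p<\infty$. This is the first assertion.

For the second, fix a large $\lambda$. On $\mathbb T=\mathbb R/\Z$ define
\[
\varphi_N=6N\one_{[0,1/(6N)]},\qquad U_N(\theta)=\sum_{N/\lambda<n\le N}\frac{\varphi_N(\theta-2\alpha n)}{n}.
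\]
The points $2\alpha n$, $n\le N$, are $c/N$-separated in $\mathbb T$ for some $c>0$. Hence $0\le U_N\le C\lambda$. As $N\to\infty$ the integral of $U_N$ tends to $\log\lambda$. Every other Fourier coefficient tends to zero, by summation by parts. So $U_N\to\log\lambda$ weakly in $L^2(\mathbb T)$. By Mazur's lemma there is a finite convex combination
\begin{equation}\label{mazur}
U=\sum_Nt_NU_N\quad\text{with}\quad\|U-\log\lambda\|_{L^2(\mathbb T)}\le1.
\end{equation}
This is the step at which blocks of many different scales are combined.

Let $L$ be an integer exceeding all the $N$ used in \eqref{mazur}. Put
\[
f_{N,\theta}(y)=\one_{[1,2L]}(y)\,e(\alpha y^2+\theta y)\,\varphi_N(\theta+2\alpha y),\qquad f_\theta=\sum_Nt_Nf_{N,\theta}.
\]
Then $\int_{\mathbb T}\|f_\theta\|_1\,d\theta=2L$ and $\int_{\mathbb T}\|f_{N,\theta}\|_2^2\,d\theta=12NL$. By \eqref{tail} and convexity, the function $R_\theta=\sum_Nt_NT_{>N}f_{N,\theta}$ satisfies
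\begin{equation}\label{rem}
\int_{\mathbb T}\|R_\theta\|_2^2\,d\theta\le CL,
\end{equation}
with $C$ independent of $\lambda$.

Let $L<x\le2L$ and $1\le n\le N$, and write $\theta'=\theta+2\alpha(x-n)$. Expanding the squares, we find
\[
e(\alpha n^2)f_{N,\theta}(x-n)=e(\alpha x^2+\theta x)\,e(-n\theta')\,\varphi_N(\theta').
\]
The first factor on the right depends on neither $n$ nor $N$. The second has real part at least $\frac12$ whenever $\varphi_N(\theta')\ne0$. Consequently
\[
|T_+f_\theta(x)|\ge\tfrac12U(\theta+2\alpha x)-|R_\theta(x)|,\qquad L<x\le2L.
\]
By \eqref{mazur}, \eqref{rem} and Chebyshev's inequality, for large $\lambda$ we have
\[
\int_{\mathbb T}\big|\{x:|T_+f_\theta(x)|>\tfrac14\log\lambda\}\big|\,d\theta\ge\frac L2.
\]
A weak type $(1,1)$ estimate with constant $A$ would bound the left side by $8AL/\log\lambda$. Thus $A\ge\frac1{16}\log\lambda$ for all large $\lambda$, which is impossible.\qed

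\end{document}
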